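\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title[Diameters of closed hyperbolic manifolds]{An almost dimension-free lower bound for the diameter of closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the Selberg trace formula twisted by symmetric powers of the holonomy, we prove that every closed hyperbolic $n$-manifold has diameter at least $n^{-o(1)}$. Up to this subpolynomial factor, this answers the manifold case of a question of Gorodski, Lange, Lytchak, and Mendes. Moreover, we show that in odd dimensions, closed hyperbolic manifolds of bounded diameter have volume at least $n^{-n/2-o(n)}$, the order given in even dimensions by the Gauss--Bonnet theorem.
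\end{abstract}

\maketitle

\section{Introduction}

It has been known since the work of Ka\v zdan and Margulis \cite{KM} that a hyperbolic manifold of given dimension $n$ cannot be arbitrarily small, but the dependence on $n$ is poorly understood (cf.\ \cite[\S5]{Bel}). In positive curvature, the diameter has a positive lower bound independent of the dimension for spherical space forms \cite{McG}, for finite quotients of spheres \cite{Gre}, and for all isometric quotients of spheres of dimension at least two other than a point \cite{GLLM}. Gorodski, Lange, Lytchak, and Mendes ask in \cite[\S1.2]{GLLM} whether there is likewise a universal lower bound for the diameter of hyperbolic manifolds, or orbifolds.

For manifolds of even dimension, the Gauss--Bonnet theorem gives such a bound. In odd dimensions, the explicit bounds that we know of \cite{Mar,FH,Kel} decay exponentially with $n$, and the known volume bounds (see also \cite{AW}) are of size $e^{-cn^2}$ or smaller. These results rest on forms of the Zassenhaus--Margulis lemma. By an example of Kapovich, the Margulis constant of $\HH^n$ is $O(n^{-1/2})$ \cite[\S5]{Bel}, so a direct application of the Margulis lemma cannot give more than a fixed negative power of $n$.

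In this paper, by combining the Selberg trace formula with optimal transport, we obtain a bound that decays more slowly than every power of $n$.

\begin{theorem}\label{thm:diam}
For every $\eta>0$, there exists $c_\eta>0$ such that every closed hyperbolic manifold $M$ of dimension $n\geq2$ satisfies
\[ \diam(M)\geq c_\eta\,n^{-\eta}. \]
\end{theorem}

This falls short of a universal constant, whose existence remains open. We deduce Thm.\,\ref{thm:diam} from a volume bound. Let $\omega_n=n^{-n/2+o(n)}$ denote the volume of the unit ball in $\R^n$. For even $n$, the Gauss--Bonnet theorem gives $\vol(M)\geq\frac12\vol(S^n)\geq\omega_n$. In all dimensions, we have the following theorem.

\begin{theorem}\label{thm:vol}
Let $\eta>0$ and $D\geq1$. If $n$ is sufficiently large in terms of $\eta$ and $D$, then every closed hyperbolic $n$-manifold $M$ with $\diam(M)\leq D$ satisfies
\[ \vol(M)>n^{-\eta n}\,\omega_n. \]
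\end{theorem}

To prove Thm.\,\ref{thm:vol}, we suppose that it fails. The identity term of the trace formula is then negligible for a large family of test functions. Since the closed geodesics contribute positively, the number $N(\Lambda)$ of Laplace eigenvalues up to $\Lambda^2$ grows at most linearly on a range of $\Lambda$ starting at a constant multiple of $n$. In Sec.\,\ref{sec:count}, we prove that such growth forces $N(\Lambda)\leq\Lambda^{O(1)}$, with an exponent independent of the dimension. In Sec.\,\ref{sec:geo}, we compare the contribution of a single closed geodesic with the whole spectral side. We conclude that the characteristic polynomial of the holonomy of a short geodesic is never smaller than $n^{-O(1)}$ at a certain point near $1$.

On the other hand, the trivial representation of $\SO_0(n,1)$ forces the $j$th moment of a truncated reciprocal of this polynomial to be at least about $n^{j^2/2}$. This is the growth familiar from moments of characteristic polynomials of random orthogonal matrices \cite{KS}, and for large $j$ it exceeds $n^{O(j)}$. The difficulty is that a cluster of eigenvalues near $1$ can make the truncation much larger than the reciprocal itself. In Sec.\,\ref{sec:char}, we overcome this by multiplying truncations of two different lengths, and in Sec.\,\ref{sec:vol} we reach a contradiction.

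Finally, in Sec.\,\ref{sec:diam}, we prove Thm.\,\ref{thm:diam} and the following corollary.

\begin{corollary}\label{cor}
Let $\eta>0$, and let $M$ be a closed hyperbolic $n$-manifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The first positive Laplace eigenvalue of $M$ is at most $C_\eta\,n^{2+\eta}$.
\item If $\diam(M)\leq D$ and $n$ is sufficiently large in terms of $\eta$ and $D$, then $M$ contains an embedded ball of radius $n^{-\eta}$.
\end{enumerate}
\end{corollary}

In dimensions two and three, positivity in the trace formula has been used to bound eigenvalues and systoles in \cite{FP} and \cite{BMP}.

\section{Preliminaries}

\subsection{Basic notation}
All manifolds are connected. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the dimension or on the manifold, and each section specifies the parameters on which they may depend.

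Until Sec.\,\ref{sec:diam}, unless stated otherwise, $n=2\rho+1\geq3$ is odd,
\[ G=\SO_0(n,1)\supseteq K=\SO(n)\supseteq L=\SO(n-1), \]
and $M=\Gamma\backslash\HH^n$, where $\Gamma$ is a torsion-free cocompact lattice in $G$. We write the Laplace eigenvalues of $M$ as $\lambda_i=\rho^2+r_i^2$, with $r_i\in\R_{\geq0}\cup\mathrm i[0,\rho]$, and let
\[ N(\Lambda)=\#\{i:\lambda_i\leq\Lambda^2\}. \]

Every $\gamma\in\Gamma\setminus\{1\}$ has a translation length $\ell_\gamma>0$ and a holonomy $R_\gamma\in L$, defined up to conjugacy, with eigenvalues $e^{\pm\mathrm i\theta_1},\ldots,e^{\pm\mathrm i\theta_\rho}$ on $\C^{n-1}$. The centralizer of $\gamma$ in $\Gamma$ is infinite cyclic, and we denote the translation length of its generator by $\ell^0_\gamma$. We let
\[ J_\gamma=\prod_{i=1}^\rho(2\cosh\ell_\gamma-2\cos\theta_i)\qquad\text{and}\qquad w_\gamma=\frac{\ell^0_\gamma}{J_\gamma}. \]
The symbol $\sum_\gamma$ denotes a sum over the non-trivial conjugacy classes of $\Gamma$.

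\subsection{Representations of $K$ and $L$}\label{subsec:K}
We identify an irreducible representation $\sigma$ of $L$ with its highest weight $\sigma_1\geq\ldots\geq\sigma_{\rho-1}\geq|\sigma_\rho|$ and denote by $q(\sigma)$ the number of non-zero entries.

Let $\mathcal R^+$ be the set of finite linear combinations of irreducible characters of $K$ with non-negative real coefficients. Its elements are real-valued, and it is closed under products. We write $\Phi\succeq\Phi'$ if $\Phi-\Phi'\in\mathcal R^+$. For the character $\Phi$ of a representation $E$ of $K$ and an admissible representation $\pi$ of $G$, we let
\[ [\Phi:\sigma]=\dim\Hom_L(\sigma,E)\qquad\text{and}\qquad[\pi:\Phi]=\dim\Hom_K(E,\pi). \]
We extend both symbols linearly to $\mathcal R^+$.

Let $s_p$ be the character of $\mathrm{Sym}^p\C^n$. We have
\begin{equation}\label{eq:sp}
|s_p|\leq2^{n+p}\qquad\text{and}\qquad\sum_{p\leq T}|s_p|\leq(2eT/n)^n\quad\text{for }T\geq n.
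\end{equation}
If $[s_{p_1}\cdots s_{p_m}:\sigma]\neq0$ and $m<\rho$, then $\sigma_1\leq p_1+\ldots+p_m$ and $q(\sigma)\leq m$. Indeed, $\sigma$ occurs in the polynomials in $m$ vectors of $\R^{n-1}$, so it has a non-zero $\SO(n-1-m)$-fixed vector, and the bound on $q(\sigma)$ follows from the branching law.

\subsection{Irreducible unitary representations of $G$}
Let $\pi_{\sigma,r}$ denote the principal series of $G$, normalized to be unitary for real $r$. For $q(\sigma)\leq t\leq\rho$, let $\sigma^{(t)}$ be obtained from $\sigma$ by replacing its first $t-q(\sigma)$ zero entries by ones. We use the following classical result (see \cite{Hir}, \cite{Col}, or \cite{ABF}).

\begin{lemma}\label{lem:dual}
Every irreducible unitary representation $\pi$ of $G$ is of one of the following types.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\pi=\pi_{\sigma,r}$ with $r\in\R_{\geq0}\cup\mathrm i\left]0,\rho\right[$. In this case, we let $r_\pi=r$.
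\item $\pi$ is the Langlands quotient $\pi_\sigma$ of $\pi_{\sigma,\mathrm i(\rho-q)}$, where $q=q(\sigma)<\rho$. In this case, we let $r_\pi=\mathrm i(\rho-q)$. The representation $\pi_\sigma$ contains the $K$-type of highest weight $\sigma$, and in the Grothendieck group,
\[ \pi_\sigma=\sum_{t=q}^\rho(-1)^{t-q}\,\pi_{\sigma^{(t)},\mathrm i(\rho-t)}. \]
For $\sigma=0$, it is the trivial representation $\mathbf1$.
\end{enumerate}
\end{lemma}

Given $\Phi\in\mathcal R^+$ and an even function $h$, we accordingly define
\begin{equation}\label{eq:Theta}
\Theta_\pi(\Phi,h)=\begin{cases}[\Phi:\sigma]\,h(r)&\text{in case (i),}\\[2pt] \sum_{t=q}^\rho(-1)^{t-q}\,[\Phi:\sigma^{(t)}]\,h(\mathrm i(\rho-t))&\text{in case (ii).}\end{cases}
\end{equation}
By Frobenius reciprocity, $\Theta_\pi(\Phi,1)=[\pi:\Phi]$.

\subsection{The Selberg trace formula}
We call $(g,h)$ an admissible pair if $g\in C^\infty(\R)$ is even, $g(\ell)$ and each of its derivatives are $O(e^{-n|\ell|})$, and $h(r)=\int_\R g(\ell)e^{\mathrm ir\ell}\,d\ell$. Let $m_\pi$ be the multiplicity of $\pi$ in $L^2(\Gamma\backslash G)$.

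\begin{proposition}\label{prop:tf}
Let $\Phi\in\mathcal R^+$, and let $(g,h)$ be an admissible pair. Then, with absolute convergence,
\begin{equation}\label{eq:tf}
\sum_\pi m_\pi\Theta_\pi(\Phi,h)=I(\Phi,h)+\sum_\gamma w_\gamma\Phi(R_\gamma)g(\ell_\gamma),
\end{equation}
where $I(\Phi,h)$ equals
\[ \vol(M)\frac{n\omega_n}{(2\pi)^n}\sum_\sigma[\Phi:\sigma]\dim\sigma\int_0^\infty h(r)\prod_{i=1}^\rho\left(r^2+(\sigma_i+\rho-i)^2\right)dr. \]
For $\Phi=1$, the left-hand side of \eqref{eq:tf} is $\sum_ih(r_i)$.
\end{proposition}

\begin{proof}
Suppose that $g$ has compact support. The function $(\sigma,r)\mapsto[\Phi:\sigma]h(r)$ is Weyl group invariant. By the invariant Paley--Wiener theorem \cite{CD}, it equals $\tr\pi_{\sigma,r}(f)$ for some $K$-finite $f\in C_c^\infty(G)$. By Lem.\,\ref{lem:dual}, \eqref{eq:tf} is the trace formula \cite[\S6]{Wal} for $f$ (see \cite[\S2]{MP} for the Plancherel polynomials).

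The general case follows by cutting off $g$ and using dominated convergence. Indeed, for fixed $M$ and $\Phi$, the spectral counting function grows polynomially, and there are $O(e^{2\rho t})$ classes with $\ell_\gamma\leq t$.
\end{proof}

Suppose that $\vol(M)\leq\varepsilon^n\omega_n$ and that $|\sigma_1|\leq T$ whenever $[\Phi:\sigma]\neq0$. Since $\omega_n^2\leq(2\pi e/n)^n$, we have
\begin{equation}\label{eq:id}
|I(\Phi,h)|\leq\Phi(1)\,n\left(\frac{e\varepsilon}n\right)^n\int_0^\infty|h(r)|\,(r+T+n)^{n-1}\,dr.
\end{equation}

\subsection{Optimal transport}
Let $W$ be the quadratic Wasserstein distance between probability measures on $M$, and let $\Ent(f\,dx)=\int_Mf\log f\,dx$. Let $\nu$ and $\nu'$ be absolutely continuous probability measures of finite entropy. Since the Ricci curvature of $M$ is at least $-n$, the following holds.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} There is a Lipschitz function $\varphi$ such that $y(x)=\exp_x(-\nabla\varphi(x))$ transports $\nu$ optimally to $\nu'$. For $\nu$-almost every $x$, we have $d(x,y(x))=|\nabla\varphi(x)|$ and, for all $x'\in M$,
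\[ \varphi(x')-\varphi(x)\leq\tfrac12d(x',y(x))^2-\tfrac12d(x,y(x))^2. \]
\item\label{T2} For $\tau\in[0,1]$, the image $\nu^\tau$ of $\nu$ under $\exp(-\tau\nabla\varphi)$ satisfies
\[ \Ent(\nu^\tau)\leq(1-\tau)\Ent(\nu)+\tau\Ent(\nu')+\tfrac n2\tau W(\nu,\nu')^2. \]
\item\label{T3} If $\nu=\psi^2dx$ with $\psi\in H^1(M)$, then
\[ \Ent(\nu)\leq\Ent(\nu')+2\|\nabla\psi\|_2\,W(\nu,\nu')+\tfrac n2W(\nu,\nu')^2. \]
\item\label{T4} $W(\nu,\nu')\leq2\sup\left\{\int f\,d(\nu-\nu'):f\in C^1(M),\ \int|\nabla f|^2d\nu\leq1\right\}$.
\end{enumerate}
Here, \ref{T1} is McCann's theorem \cite{McC}, and \ref{T2} is the displacement convexity of entropy \cite[Ch.\,17]{Vil}. The claim \ref{T3} is the HWI inequality \cite[Ch.\,20]{Vil}, extended to $H^1(M)$ by approximation, and \ref{T4} is due to Peyre \cite{Pey}.

\section{Eigenvalue counting functions of linear growth}\label{sec:count}

In this section, we prove the following proposition. Dimension-free relations between eigenvalues under a lower curvature bound were studied by transport methods in \cite{FS}.

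\begin{proposition}\label{prop:count}
Given $C_0,D\geq1$, there exist $A_1,\alpha_1\geq1$, depending only on $C_0$ and $D$, with the following property. If $\diam(M)\leq D$, $\Lambda\geq n$, and
\begin{equation}\label{eq:linear}
N(a\Lambda)\leq C_0\,a\,N(\Lambda),\qquad1\leq a\leq A_1,
\end{equation}
then $N(\Lambda)\leq\Lambda^{\alpha_1}$.
\end{proposition}

We assume the hypotheses of the proposition and write $N=N(\Lambda)$. All constants in this section depend only on $C_0$ and $D$. We will apply \eqref{eq:linear} with two such constants $a$, and $A_1$ is the larger one. In the first lemma, the use of the normalized spectral embedding follows \cite{LOT}.

\begin{lemma}\label{lem:sets}
There exist $b,B>0$, depending only on $C_0$, such that $M$ contains at least $bN$ disjoint open sets whose first Dirichlet eigenvalues are at most $B\Lambda^2$.
\end{lemma}

\begin{proof}
Let $\Xi:M\to\R^N$ be the vector of the first $N$ orthonormal real eigenfunctions. One of them is constant, so $\Xi$ vanishes nowhere. We let
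\[ \xi=\Xi/|\Xi|,\qquad d\mu=|\Xi|^2dx,\qquad\kappa(x,y)=|\langle\xi(x),\xi(y)\rangle|. \]
Then $\mu(M)=N$, $\int|\nabla\Xi|^2\leq\Lambda^2N$, and
\begin{equation}\label{eq:iso}
\int_M\kappa(x,y)^2\,d\mu(y)=1,\qquad x\in M.
\end{equation}
Fix an integer $k\geq1$ such that $0.99^{2k-2}\leq b_0:=1/(8C_0\sqrt k)$. The map $\Xi_k=|\Xi|\,\xi^{\otimes k}$ satisfies $|\nabla\Xi_k|^2\leq k|\nabla\Xi|^2$. Thus, the positive operator $\mathcal T$ with kernel $\langle\Xi_k(x),\Xi_k(y)\rangle$ satisfies $\tr\mathcal T=N$ and $\tr(\Delta\mathcal T)\leq k\Lambda^2N$.

Let $\Pi$ be the spectral projection of $\Delta$ for $[0,4k\Lambda^2]$. Then $\tr(\Pi\mathcal T)\geq3N/4$, and by \eqref{eq:linear} the rank of $\Pi$ is at most $2C_0\sqrt kN$. By the Cauchy--Schwarz inequality,
\[ \iint\kappa^{2k}\,d\mu\,d\mu=\tr\mathcal T^2\geq2b_0N. \]
By \eqref{eq:iso}, the pairs with $\kappa<0.99$ contribute at most $b_0N$. Hence the sets $E_x=\{\kappa(x,\cdot)\geq0.99\}$ satisfy $\int\mu(E_x)\,d\mu(x)\geq b_0N$. As $\mu(E_x)\leq2$, the set $E=\{x:\mu(E_x)\geq b_0/2\}$ has $\mu$-measure at least $b_0N/4$.

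Choose a maximal family $x_1,\ldots,x_m\in E$ with $\kappa(x_i,x_j)<1/2$ for $i\neq j$. By \eqref{eq:iso}, $\mu\{\kappa(x_i,\cdot)\geq1/2\}\leq4$, so $m\geq b_0N/16$. Since $2\arccos0.9<\pi/3$, the Lipschitz functions
\[ u_i=\left(|\langle\Xi,\xi(x_i)\rangle|-0.9\,|\Xi|\right)_+ \]
have disjoint supports. Moreover, $\|u_i\|_2^2\geq0.09^2\,b_0/2$ and $\sum_i\|\nabla u_i\|_2^2\leq4\Lambda^2N$. Thus, at least half of the sets $\{u_i>0\}$ have the required property.
\end{proof}

Let $A\geq\sqrt{2(B+1)}$ be a constant, to be chosen in the proof of Lem.\,\ref{lem:doubling}.

\begin{lemma}\label{lem:cells}
There exist positive integers $m_1,m_2$, depending only on $C_0$ and $A$, and a set $\mathcal M$ of at least $bN/2$ mutually singular probability measures $\nu=\psi^2dx$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\psi\in H^1(M)$ and $\|\nabla\psi\|_2^2\leq(B+1)\Lambda^2$.
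\item $\Var_\nu(f)\leq m_1\Lambda^{-2}\int|\nabla f|^2d\nu$ for every Lipschitz function $f$.
\item Among any $m_2$ Lipschitz functions $f_i$ with $\int|\nabla f_i|^2d\nu\leq1$, there are two whose difference has variance at most $16/(A\Lambda)^2$ under $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the min-max principle and \eqref{eq:linear}, the sets of Lem.\,\ref{lem:sets} have altogether at most $C_0AN$ Dirichlet eigenvalues in $[0,A^2\Lambda^2]$. Thus, at least half of them have at most $m_1=\lceil2C_0A/b\rceil$ such eigenvalues. This bound passes to open subsets. We construct one measure in each such set $\Omega$.

Replace $\Omega$ by a component with the same first Dirichlet eigenvalue $\lambda_1(\Omega)$. If $\lambda_2(\Omega)<\lambda_1(\Omega)+\Lambda^2/m_1$, consider the two sets on which a second eigenfunction is positive and negative, respectively. Both have first eigenvalue at most $\lambda_2(\Omega)$. We put one aside and repeat the procedure with the other. After $m_1$ splittings, we would have $m_1+1$ disjoint sets with first eigenvalue at most $(B+1)\Lambda^2$, which is impossible. We thus arrive at a set $\Omega$ with
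\[ \lambda_1(\Omega)\leq(B+1)\Lambda^2\qquad\text{and}\qquad\lambda_2(\Omega)-\lambda_1(\Omega)\geq\Lambda^2/m_1. \]

Let $\psi=\psi_1,\psi_2,\ldots$ be its orthonormal Dirichlet eigenfunctions. Then (i) holds. If $f$ is Lipschitz and $f\psi=\sum_ia_i\psi_i$, then
\[ \Var_\nu(f)=\sum_{i\geq2}a_i^2\qquad\text{and}\qquad\int|\nabla f|^2d\nu=\sum_{i\geq2}(\lambda_i(\Omega)-\lambda_1(\Omega))\,a_i^2, \]
which gives (ii). If the last integral is at most $1$, then $\sum_{i>m_1}a_i^2\leq2/(A\Lambda)^2$, and $(a_2,\ldots,a_{m_1})$ lies in a ball of radius $\sqrt{m_1}/\Lambda$. Covering this ball by sets of diameter $1/(A\Lambda)$, we obtain (iii).
\end{proof}

Let $B'=2\sqrt{B+1}+D$. Since $W\leq D$ and $n\leq\Lambda$, \ref{T3} gives
\begin{equation}\label{eq:hwi}
\Ent(\nu)\leq\Ent(\nu')+B'\Lambda\,W(\nu,\nu')
\end{equation}
for every $\nu\in\mathcal M$ and every probability measure $\nu'$ of finite entropy.

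\begin{lemma}\label{lem:doubling}
There exist constants $A$ and $C_1\geq1$ such that for every $\nu\in\mathcal M$ and $s>0$, the set $\mathcal B=\{\nu'\in\mathcal M:W(\nu,\nu')\leq s\}$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\#\mathcal B\leq e^{2B'\Lambda s}$.
\item If $s\geq C_1/\Lambda$, then among any $m_2$ elements of $\mathcal B$, there are two at distance at most $s/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The average $\overline\nu$ of the elements of $\mathcal B$ satisfies $W(\nu,\overline\nu)\leq s$. By their mutual singularity and two applications of \eqref{eq:hwi},
\[ \Ent(\nu)-B'\Lambda s\leq\Ent(\overline\nu)\leq\Ent(\nu)+B'\Lambda s-\log\#\mathcal B. \]

(ii) Let $\varphi_i$ be the potentials \ref{T1} for the transport of $\nu$ to the given measures $\nu_i$. Then $\int|\nabla\varphi_i|^2d\nu\leq s^2$. By Lem.\,\ref{lem:cells}(iii), after renumbering and adding a constant to $\varphi_1$, the function $f=\varphi_1-\varphi_2$ satisfies $\|f\|_{L^2(\nu)}\leq4s/(A\Lambda)$.

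Let $\tau=10^{-5}/(B'\Lambda s)$, and let $\nu_i^\tau$ be as in \ref{T2}. The measure $\mu_i=\frac12(\nu+\nu_i^\tau)$ satisfies $W(\nu,\mu_i)\leq\tau s$. By \ref{T2} and \eqref{eq:hwi},
\[ \Ent(\nu_i^\tau)\leq\Ent(\nu)+2B'\Lambda\tau s\qquad\text{and}\qquad\Ent(\mu_i)\geq\Ent(\nu)-B'\Lambda\tau s. \]
Hence the relative entropies of $\nu$ and $\nu_i^\tau$ with respect to $\mu_i$ have the sum
\[ \Ent(\nu)+\Ent(\nu_i^\tau)-2\Ent(\mu_i)\leq4\cdot10^{-5}. \]
By Pinsker's inequality, the total variation distance between $\nu$ and $\nu_i^\tau$ is at most $0.01$.

For $i\in\{1,2\}$, let $x_i$ be a random point with law $\nu$. Let $z_i$ and $y_i$ be its images under $\exp(-\tau\nabla\varphi_i)$ and $\exp(-\nabla\varphi_i)$, respectively. We couple the two triples so that $z_1=z_2$ with probability at least $0.98$. By Chebyshev's inequality, the event
\[ \mathcal E:\qquad z_1=z_2=:z,\qquad d(x_i,y_i)\leq10s,\qquad|f(x_i)|\leq\frac{40s}{A\Lambda}\qquad(i=1,2) \]
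has probability at least $1/2$.

On $\mathcal E$, write $y_i=\exp_z(v_i)$ and $x_i=\exp_z(-\tau'v_i)$, where $\tau'=\tau/(1-\tau)$ and $d(x_i,y_i)=(1+\tau')|v_i|$. In $\HH^n$, the Hessian of $d^2/2$ is at most $1+d$. Lifting to $\HH^n$, we therefore get
\[ \tfrac12d(x_1,y_2)^2\leq\tfrac12|v_2|^2+\tau'\langle v_1,v_2\rangle+C_D\tau^2s^2, \]
where $C_D$ depends only on $D$. By \ref{T1}, it follows that
\[ \varphi_2(x_1)-\varphi_2(x_2)\leq\tau'\langle v_1-v_2,v_2\rangle+C_D\tau^2s^2. \]
Adding the same inequality with the indices interchanged gives
\[ f(x_2)-f(x_1)\leq-\tau'|v_1-v_2|^2+2C_D\tau^2s^2, \]
and hence
\[ |v_1-v_2|^2\leq\left(\frac{8\cdot10^6B'}A+2C_D\tau\right)s^2. \]
The map $\exp_z$ is $e^D$-Lipschitz on the ball of radius $D$, and $\tau\leq1/C_1$. We can thus fix $A$, in terms of $B$ and $D$ only, so that $d(y_1,y_2)\leq s/4$ on $\mathcal E$ for all sufficiently large $C_1$. This also fixes $m_1$ and $m_2$.

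The law of $y_i$ conditioned on $\mathcal E$ is at most $2\nu_i$. By \ref{T4} and Lem.\,\ref{lem:cells}(ii), it lies within distance $2\sqrt{2m_1}/\Lambda$ of $\nu_i$. Thus, $W(\nu_1,\nu_2)\leq s/4+4\sqrt{2m_1}/\Lambda$, which is at most $s/2$ if $C_1\geq16\sqrt{2m_1}$.
\end{proof}

\begin{proof}[Proof of Prop.\,\ref{prop:count}]
By Lem.\,\ref{lem:doubling}(ii), every ball of radius $s\geq C_1/\Lambda$ in $(\mathcal M,W)$ is covered by $m_2$ balls of radius $s/2$. Starting from $s=D$, we cover $\mathcal M$ by at most $m_2^{1+\log_2(D\Lambda)}$ balls of radius $C_1/\Lambda$. By Lem.\,\ref{lem:doubling}(i), each has at most $e^{2B'C_1}$ elements. Since $\#\mathcal M\geq bN/2$, the proposition follows.
\end{proof}

\section{Closed geodesics on manifolds of small volume}\label{sec:geo}

Let $\eta>0$ and $D\geq1$. In this section, we assume that $n$ is sufficiently large in terms of $\eta$ and $D$, and that
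\begin{equation}\label{eq:small}
\diam(M)\leq D\qquad\text{and}\qquad\vol(M)\leq\varepsilon^n\omega_n,\qquad\text{where }\varepsilon=n^{-\eta}.
\end{equation}
The constants $C$ and $c$ are absolute.

Let $h_0(x)=e^{-\cosh x}$, and let $g_0$ be its inverse Fourier transform. Shifting the contour to $\Im x=\pm1$, we see that $g_0(t)$ and its derivatives are $O(e^{-|t|})$. The function $g_1=g_0^2*e^{-|\cdot|}$ has Fourier transform $h_1(x)=(h_0*h_0)(x)/(\pi(1+x^2))$. For real $t$ and $x$, we have
\begin{equation}\label{eq:g1}
ce^{-|t|}\leq g_1(t)\leq Ce^{-|t|}\qquad\text{and}\qquad0<h_1(x)\leq C\exp\left(-\tfrac12e^{|x|/2}\right).
\end{equation}
In particular, $c\leq h_1\leq C$ on $[0,1]\cup\mathrm i[0,\frac12]$. For $\Lambda\geq n$, the functions
\[ g_\Lambda(\ell)=\Lambda g_1(\Lambda\ell)\qquad\text{and}\qquad h_\Lambda(r)=h_1(r/\Lambda) \]
form an admissible pair.

\begin{lemma}\label{lem:mass}
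There exists $\alpha>0$, depending only on $D$, such that
\[ \sum_\gamma w_\gamma e^{-n\ell_\gamma}\leq n^\alpha. \]
\end{lemma}

\begin{proof}
Denote the sum by $S$, and let $Z=\sum_ih_n(r_i)\geq c$. Since $I(1,h_n)\geq0$, \eqref{eq:tf} gives $nS\leq CZ$. For $a\geq1$, we apply \eqref{eq:tf} to $h_{an}$ and use \eqref{eq:id} and \eqref{eq:g1} to obtain
\begin{equation}\label{eq:growth}
N(an)\leq C\sum_ih_{an}(r_i)\leq CaZ+(Ca\varepsilon\log n)^n.
\end{equation}
If $\lambda_i>(an)^2$, then $r_i\geq an/2$. Thus, for every positive integer $A_0$,
\[ Z\leq CN(A_0n)+C\sum_{a=A_0}^\infty\exp\left(-\tfrac12e^{a/4}\right)N((a+1)n). \]
We insert \eqref{eq:growth} into the sum. For a suitable absolute constant $A_0$, its first term contributes at most $Z/2$. Its second term contributes at most $(C\varepsilon\log^2n)^n=o(1)$. Hence $Z\leq CN(A_0n)$.

By \eqref{eq:growth}, the inequality in \eqref{eq:linear} now holds for $\Lambda=A_0n$, an absolute constant $C_0$, and $1\leq a\leq n^{\eta/2}$. Prop.\,\ref{prop:count} gives $N(A_0n)\leq(A_0n)^{\alpha_1}$, and the lemma follows.
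\end{proof}

In the next proof, we average over the powers of an element against the Fej\'er kernel, a device used for algebraic integers in \cite{BM}.

\begin{lemma}\label{lem:sys}
Every $\gamma\in\Gamma\setminus\{1\}$ satisfies $\ell_\gamma>n^{-4}$.
\end{lemma}

\begin{proof}
Suppose that $\ell_\gamma\leq n^{-4}$. Let $t=e^{-1/n}$ and $T=n^3$. With $\zeta$ running over the $n-1$ eigenvalues of $R_\gamma$ on $\C^{n-1}$, we define the real-valued function
\[ f(j)=-\log\prod_\zeta(1-t\zeta^j)=\sum_\zeta\sum_{m\geq1}\frac{t^m}m\,\zeta^{jm},\qquad j\in\Z. \]
Its cube is an absolutely convergent combination of characters of $\Z$ with non-negative coefficients. The products $\zeta^j\zeta^j\overline\zeta^{2j}$ show that the trivial character has coefficient at least $(n-1)t^4/2$. Since the Fej\'er kernel is non-negative,
\[ \frac1T\sum_{|j|<T}\left(1-\frac{|j|}T\right)f(j)^3\geq\frac{(n-1)t^4}2. \]
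The term with $j=0$ is at most $\log^3(2n)$, and $f$ is even. Hence $f(j)\geq cn^{1/3}$ for some $1\leq j<T$. As $j\ell_\gamma\leq1/n$, we get
\[ J_{\gamma^j}\leq e^{\rho/n-f(j)}\leq2e^{-cn^{1/3}}. \]

We may take $\gamma$ to be primitive and apply this to each $\gamma^i$ with $1\leq i\leq n^{-4}/\ell_\gamma$. Every exponent $ij$ arises from at most $n^3$ values of $i$. We thus find at least $n^{-7}/(2\ell_\gamma)$ distinct positive powers $\gamma'$ of $\gamma$ with $\ell_{\gamma'}\leq1/n$ and $w_{\gamma'}\geq\frac12\ell_\gamma e^{cn^{1/3}}$. They are pairwise non-conjugate, which contradicts Lem.\,\ref{lem:mass}.
\end{proof}

Keeping a single term in Lem.\,\ref{lem:mass} and using Lem.\,\ref{lem:sys}, we obtain the following corollary.

\begin{corollary}\label{cor:atom}
Every $\gamma\in\Gamma\setminus\{1\}$ satisfies
\[ \frac1{2\sinh(\ell_\gamma/2)\,J_\gamma}\leq\frac{w_\gamma}{(\ell^0_\gamma)^2}\leq n^{\alpha+8}e^{n\ell_\gamma}. \]
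\end{corollary}

\section{Characters of symmetric powers}\label{sec:char}

This section concerns only the group $K$. Given $k\in K$, we define
\[ F(z)=F_k(z)=\frac{e^{-nz/2}}{\det(I_n-e^{-z}k)}=\sum_{p\geq0}s_p(k)\,e^{-(p+n/2)z},\qquad\Re z>0. \]
This function is positive on $\R_{>0}$, where we let $d(r)=-rF'(r)/F(r)$. The left-hand side in Cor.\,\ref{cor:atom} equals $F_{R_\gamma}(\ell_\gamma)$.

\begin{lemma}\label{lem:F}
Let $r>0$ and $|\phi|<\pi/2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $d$ is non-decreasing, and $0\leq d(r)\leq n(1+r)$. In particular, $F(r')\leq F(r)(r/r')^{d(r)}$ for $r'\geq r$.
\item $|F(re^{\mathrm i\phi})|\leq F(r)\exp\left(d(r)/\cos^2\phi\right)$.
\item If $|\phi|\leq\phi_1<\phi_2<\pi/2$ and $\vartheta=\sin^2\phi_1/\sin^2\phi_2$, then
\[ |F(re^{\mathrm i\phi})|\leq F(r)^{1-\vartheta}\,|F(re^{\mathrm i\phi_2})|^\vartheta. \]
\end{enumerate}
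\end{lemma}

\begin{proof}
We have $F(z)^{-2}=\prod_\theta(2\cosh z-2\cos\theta)$, where $e^{\mathrm i\theta}$ runs over the $n$ eigenvalues of $k$. This gives $d(r)\leq\frac{nr}2\coth\frac r2\leq n(1+r)$. It also shows that $F^{-2}$ is an entire function of $z^2$ of order $1/2$ whose zeros $-a_1,-a_2,\ldots$ are real and non-positive. Let $u_i=r^2/(r^2+a_i)$. By Hadamard's factorization theorem, $d(r)=\sum_iu_i$ and
\[ \log\frac{|F(re^{\mathrm i\phi})|}{F(r)}=-\frac14\sum_i\log\left(1-4u_i(1-u_i)\sin^2\phi\right). \]
This implies (i) and, since $-\log(1-x)\leq x/(1-x)$, also (ii). The right-hand side is a non-negative convex function of $\sin^2\phi$ that vanishes at $0$, which gives (iii).
\end{proof}

Let us fix $\delta\in\left]0,0.1\right]$ and $j\in\Z_{>0}$. In the rest of this section, constants may depend on $\delta$ and $j$, and $n$ is sufficiently large in terms of both. We let
\[ \beta=1+\delta,\qquad\beta'=1+2\delta,\qquad Q=n^\beta,\qquad P=n^{\beta^3},\qquad P_*=n^{\beta^5}. \]
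For $1<b<2$, the function
\[ S_b(x)=\frac1{2\pi\mathrm i}\int_{\Re z=a}e^{z^b-xz}\,dz,\qquad x\in\R, \]
does not depend on $a\geq0$. It is the density of a totally skewed stable law of index $b$, so it is continuous, bounded, and strictly positive \cite[Ch.\,2]{Zol}. We define two elements of $\mathcal R^+$ by
\[ \Psi=\sum_{p\leq P_*}S_\beta\left(\frac{p+n/2}P\right)s_p\qquad\text{and}\qquad\Psi_0=\sum_{p\leq P_*}S_{\beta'}\left(\frac{p+n/2}n\right)s_p. \]

Let $\mathcal C(r,\phi)$ be the contour, oriented upwards, that consists of the arc $\{|z|=r,\ |\arg z|\leq\phi\}$ and the rays $\{|z|\geq r,\ \arg z=\pm\phi\}$. We fix angles, depending only on $\delta$, such that
\[ \frac\pi{2\beta'}<\phi_1<\phi_2<\frac\pi{2\beta}<\phi_3<\frac\pi2. \]

\begin{lemma}\label{lem:contour}
For all $k\in K$ and $r>0$, we have
\begin{align*}
\Psi(k)&=\frac P{2\pi\mathrm i}\int_{\mathcal C(r,\phi_3)}F(z)e^{(Pz)^\beta}dz+O(e^{-P_*}),\\
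\Psi_0(k)&=\frac n{2\pi\mathrm i}\int_{\mathcal C(r,\phi_1)}F(z)e^{(nz)^{\beta'}}dz+O(e^{-P_*}).
\end{align*}
\end{lemma}

\begin{proof}
The integrands decay rapidly at infinity between the rays and the line $\Re z=2$, so we may integrate over that line instead. Termwise integration gives the sums defining $\Psi$ and $\Psi_0$, extended over all $p\geq0$. By \eqref{eq:sp}, the $p$th term is at most $2^{n+p}e^{CP^\beta-2p}$ in absolute value. Since $P^\beta=o(P_*)$, the terms with $p>P_*$ contribute $O(e^{-P_*})$.
\end{proof}

\begin{proposition}\label{prop:char}
Let $k\in K$ and $\ell>0$. Let
\[ X=\max\{1,F_k(\ell)\}\qquad\text{and}\qquad Y=\sum_{p\leq P}|s_p(k)|. \]
Then
\[ \left|\Psi(k)^j\,\Psi_0(k)\right|\leq X^{j+1}\,Y\,e^{C(1+P^\beta\ell)}. \]
\end{proposition}

\begin{proof}
Let $E=1+P^\beta\ell$, and note that $Y\geq1$. By \eqref{eq:sp}, $|\Psi|$ and $|\Psi_0|$ are at most $e^{Cn\log n}$, so we may assume that $E\leq n\log^2n$. Then $\ell\leq1$ and $(P\ell)^\beta\leq E$.

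We first choose the contours. Let $C_2=2/(\cos^2\phi_3\,|\cos\beta\phi_3|)$. For $T\in\{P,Q\}$, let $r_T$ be the largest positive solution of
\[ (Tr)^\beta=C_2\,(d(r)+E), \]
and let $d_T=d(r_T)$. By Lem.\,\ref{lem:F}(i), $r_T$ exists, $r_T=o(1)$, and $d_T\leq2n$. Moreover, $Tr_T\geq1$, $r_P\geq\ell$, and, since $d$ is non-decreasing,
\begin{equation}\label{eq:radii}
r_Q\geq(P/Q)\,r_P.
\end{equation}
For $r\geq r_T$, we have $F(r)\leq X$ and $C_2d(r)\leq(Tr)^\beta$. By Lem.\,\ref{lem:F}(ii), on the rays of $\mathcal C(r_T,\phi_3)$ we thus have $|F(z)e^{(Tz)^\beta}|\leq Xe^{-c(T|z|)^\beta}$. Estimating the arc by the same lemma, we get
\begin{equation}\label{eq:int}
\int_{\mathcal C(r_T,\phi_3)}\left|F(z)e^{(Tz)^\beta}\right|T\,|dz|\leq Xe^{C(Tr_T)^\beta}.
\end{equation}
For $T=P$, this and Lem.\,\ref{lem:contour} give
\begin{equation}\label{eq:Psi}
|\Psi(k)|\leq Xe^{C(d_P+E)}.
\end{equation}
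It remains to show that $\Psi_0$ makes up for the factor $e^{Cd_P}$.

Next, we claim that for a sufficiently large constant $C_3\geq e$ and $r_*=C_3r_Q$, we have
\begin{equation}\label{eq:ray}
|F(\zeta)|\leq CXY\qquad\text{if }\arg\zeta=\phi_2\text{ and }r_*\leq|\zeta|\leq1.
\end{equation}
By the residue theorem,
\[ F(\zeta)=\frac1{2\pi\mathrm i}\left(\int_{\Re z=2}-\int_{\mathcal C(r_Q,\phi_3)}\right)F(z)\,e^{(Qz)^\beta-(Q\zeta)^\beta}\frac{dz}{z-\zeta}. \]
We have $\Re(Q\zeta)^\beta\geq c(Q|\zeta|)^\beta$. On $\mathcal C(r_Q,\phi_3)$ and on the imaginary axis, we have $|z-\zeta|\geq c|\zeta|\geq c/Q$. By \eqref{eq:int}, the second integral is therefore $O(X)$ if $C_3$ is large enough. The first integral contributes $\sum_ps_p(k)\kappa_p$, where
\[ \kappa_p=\frac1{2\pi\mathrm i}\int_{\Re z=2}e^{(Qz)^\beta-(Q\zeta)^\beta-(p+n/2)z}\frac{dz}{z-\zeta}. \]
Moving this line to the imaginary axis, we pick up a residue of modulus at most $1$, and the remaining integral is at most $CQ\int_\R e^{-c|Qt|^\beta}dt\leq C$. Hence $|\kappa_p|\leq C$. A direct estimate gives $|\kappa_p|\leq e^{CQ^\beta-2p}$. Since $Q^\beta=o(P)$, by \eqref{eq:sp} the terms with $p>P$ contribute at most $1$. This proves \eqref{eq:ray}.

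Finally, Lem.\,\ref{lem:F}(i) and \eqref{eq:radii} give $F(r_*)\leq X(Q/P)^{d_P}e^{-d_Q}$. By Lem.\,\ref{lem:F}(iii) and \eqref{eq:ray}, it follows that
\begin{equation}\label{eq:cone}
|F(z)|\leq CXY\,n^{-cd_P}e^{-cd_Q}\qquad\text{if }|\arg z|\leq\phi_1\text{ and }r_*\leq|z|\leq1.
\end{equation}
We compute $\Psi_0(k)$ on $\mathcal C(r_*,\phi_1)$. The integral of $n|e^{(nz)^{\beta'}}|$ over this contour is at most $Ce^{2(nr_*)^{\beta'}}$. Since $r_*\leq1$ and $\beta^2-\beta'=\delta^2$, we have
\[ (nr_*)^{\beta'}\leq n^{\beta'}r_*^\beta\leq Cn^{-\delta^2}(d_Q+E). \]
By \eqref{eq:cone}, the part of the contour with $|z|\leq1$ thus contributes at most $CXYe^En^{-cd_P}$. On the part with $|z|\geq1$, we have $|F(z)|\leq e^{Cn|z|}$ by Lem.\,\ref{lem:F}, as $F(1)\leq1$. This part and the error term of Lem.\,\ref{lem:contour} contribute at most $e^{-cn^{\beta'}}$, which is at most $n^{-d_P}$ because $d_P\leq2n$. Hence
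\[ |\Psi_0(k)|\leq CXYe^E\,n^{-cd_P}. \]
We multiply by the $j$th power of \eqref{eq:Psi}. Since $c\log n\geq Cj$ for large $n$, the proposition follows.
\end{proof}

\section{A lower bound for the volume}\label{sec:vol}

\begin{proof}[Proof of Thm.\,\ref{thm:vol}]
For even $n$, the theorem follows from the Gauss--Bonnet theorem, so let $n$ be odd. A connected double cover of $M$ has volume $2\vol(M)$ and diameter at most $4D$. After adjusting $\eta$ and $D$, we may thus assume that $M$ is orientable. We suppose that \eqref{eq:small} holds and derive a contradiction for large $n$.

With $\alpha$ as in Lem.\,\ref{lem:mass}, we first choose an integer $j\geq4$ and then $\delta\in\left]0,0.1\right]$ such that
\begin{equation}\label{eq:choice}
\frac{(j-3)^2}2>(\alpha+8)(j+1)+16\qquad\text{and}\qquad\delta+(j+2)(\beta^5-1)<\eta.
\end{equation}
We use the notation of Sec.\,\ref{sec:char} and allow constants to depend on $\eta$ and $D$. We consider the elements
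\[ \Phi=\Psi^j\Psi_0,\qquad U=\sum_{p\leq4P}s_p,\qquad V=\sum_{p\leq P}s_p^2 \]
of $\mathcal R^+$ and, with $h_n$ as in Sec.\,\ref{sec:geo}, the number
\[ \mathcal Z=\sum_\pi m_\pi\,h_n(r_\pi)\,[\pi:U^3]. \]
It is finite, its terms are non-negative, and the term with $\pi=\mathbf1$ shows that $\mathcal Z\geq c$.

\smallskip
\emph{Step 1.} We prove that
\begin{equation}\label{eq:step1}
\sum_\gamma w_\gamma V(R_\gamma)e^{-n\ell_\gamma}\leq Cn^{12}\mathcal Z.
\end{equation}
We apply \eqref{eq:tf} to $V$ and $(g_n,h_n)$. By \eqref{eq:sp}, \eqref{eq:id}, and \eqref{eq:choice},
\[ |I(V,h_n)|\leq\left(C\varepsilon(P/n)^3\log n\right)^n=o(1). \]
Since $V\geq0$, by \eqref{eq:g1} it suffices to bound the spectral side from above. If $\pi$ is of type (i) in Lem.\,\ref{lem:dual}, then $\Theta_\pi(V,h_n)\leq h_n(r_\pi)[\pi:U^3]$ because $U^3\succeq V$.

Let $\pi=\pi_\sigma$. By \S\ref{subsec:K}, only the terms with $t\leq2$ occur in \eqref{eq:Theta}. The only positive ones are the term with $t=q(\sigma)$ and, for $\pi=\mathbf1$, the term with $t=2$. To bound the former, we may assume that $\sigma_1\leq2P$. Let $E$ be the $K$-type of highest weight $\sigma$, and identify $V$ with the representation it is the character of. Then
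\[ [V:\sigma]\leq\dim\Hom_L(E,V)=\dim\Hom_K\left(E,V\otimes L^2(K/L)\right). \]
Only spherical harmonics of degree at most $\sigma_1+2P\leq4P$ contribute, and these are contained in $U$. Since $\pi$ contains $E$, we get $[V:\sigma]\leq[\pi:VU]\leq[\pi:U^3]$.

It remains to bound $[V:\sigma]$ for $\sigma=(1,1,0,\ldots,0)$. The restriction of $V$ to $L$ is a sum of at most $(P+1)^5\leq n^{10}$ tensor products of two irreducible representations. Each contains $\sigma$ at most $\dim\sigma\leq n^2$ times. As $m_{\mathbf1}=1$, the spectral side is at most $\mathcal Z+Cn^{12}$, and \eqref{eq:step1} follows.

\smallskip
\emph{Step 2.} We construct a test function for which the spectral side for $\Phi$ is large. Let $u$ be a fixed integer with $u\geq\max\{j+1,1/\delta\}$, and let
\[ h(r)=\exp\left(-\prod_{t=0}^u\left(\frac{r^2+(\rho-t)^2}{P_*^2}\right)^2\right). \]
The product is a monic polynomial in $r/P_*$ of degree $4u+4$ with bounded coefficients. Hence $|h(r)|\leq C\exp(-c|r/P_*|^{4u+4})$ for $|\Im r|\leq P_*$. By shifting contours, we see that $h$ belongs to an admissible pair $(g,h)$ with
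\begin{equation}\label{eq:g}
|g(\ell)|\leq CP_*e^{-P_*|\ell|}.
\end{equation}
Moreover, $h\geq c\,h_n$ on $\R\cup\mathrm i[0,\rho]$ by \eqref{eq:g1}.

By \S\ref{subsec:K}, only the terms with $t\leq j+1$ occur in \eqref{eq:Theta} for $\Phi$, and for these $h(\mathrm i(\rho-t))=1$. Therefore, for every $\pi$,
\[ \Theta_\pi(\Phi,h)=h(r_\pi)\,[\pi:\Phi]\geq c\,h_n(r_\pi)\,[\pi:\Phi]. \]
The strict positivity of $S_\beta$ and $S_{\beta'}$ gives $\Psi\succeq cU$ and $\Psi_0\succeq c$. Thus, with $m=j-3$,
\[ \Phi\succeq c\,U^j\succeq c\,[\mathbf1:U^m]\,U^3. \]
The number $[\mathbf1:U^m]$ is the dimension of the space of $K$-invariant polynomials in $m$ vectors of $\R^n$ that have degree at most $4P$ in each vector. The $m(m+1)/2$ inner products of these vectors are algebraically independent, and the monomials in them with exponents at most $P/m$ belong to this space. Hence $[\mathbf1:U^m]\geq c\,n^{m^2/2}$, and
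\begin{equation}\label{eq:step2}
\sum_\pi m_\pi\Theta_\pi(\Phi,h)\geq c\,n^{(j-3)^2/2}\,\mathcal Z.
\end{equation}

\smallskip
\emph{Step 3.} We bound the corresponding geometric side. By \eqref{eq:sp}, \eqref{eq:id} with $T=(j+1)P_*$, and \eqref{eq:choice},
\[ |I(\Phi,h)|\leq\left(C\varepsilon\,n^\delta(P_*/n)^{j+2}\right)^n=o(1). \]
We have $\sum_{p\leq P}|s_p|\leq(P+2)V\leq n^2V$, since $V\geq1$. Thus, Prop.\,\ref{prop:char} and Cor.\,\ref{cor:atom} give
\[ |\Phi(R_\gamma)|\leq Cn^{(\alpha+8)(j+1)+2}\,V(R_\gamma)\,e^{CP^\beta\ell_\gamma}. \]
Since $P^\beta=o(P_*)$ and $P_*\leq n^2$, it follows from \eqref{eq:g} and \eqref{eq:step1} that
\[ |I(\Phi,h)|+\sum_\gamma w_\gamma\left|\Phi(R_\gamma)g(\ell_\gamma)\right|\leq Cn^{(\alpha+8)(j+1)+16}\,\mathcal Z. \]
By \eqref{eq:tf} and \eqref{eq:choice}, this contradicts \eqref{eq:step2} for large $n$.
\end{proof}

\section{Diameter, first eigenvalue, and embedded balls}\label{sec:diam}

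In this section, $M=\Gamma\backslash\HH^n$ is any closed hyperbolic manifold of dimension $n\geq2$, and $\rho=(n-1)/2$. A ball of radius $r$ in $\HH^n$ has volume at most $\omega_n\sinh^nr$.

\begin{proof}[Proof of Thm.\,\ref{thm:diam}]
We may assume that $\diam(M)\leq1$. For large $n$, Thm.\,\ref{thm:vol} gives $\sinh\diam(M)>n^{-\eta}$. In each of the finitely many remaining dimensions, the diameter has a positive lower bound by the Ka\v zdan--Margulis theorem \cite{KM}.
\end{proof}

\begin{proof}[Proof of Cor.\,\ref{cor}]
(i) Let $r=\diam(M)/2$. By Cheng's comparison theorem \cite{Che}, the first positive eigenvalue of $M$ is at most the first Dirichlet eigenvalue of a ball of radius $r$ in $\HH^n$. The radial Laplacian is conjugate to $-\frac{d^2}{dt^2}+\rho^2+\rho(\rho-1)\sinh^{-2}t$. A test function supported in $[r/2,r]$ gives the bound $\rho^2+4(\rho^2+\pi^2)/r^2$, and we apply Thm.\,\ref{thm:diam} with $\eta/2$.

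(ii) Let $m(t)=\int_M\#\{\gamma\neq1:d(x,\gamma x)\leq t\}\,dx$. In upper half-space coordinates in which $\gamma(v,y)=e^{\ell_\gamma}(R_\gamma v,y)$, the point $x=(v,y)$ satisfies
\[ 2\cosh d(x,\gamma x)=2\cosh\ell_\gamma+y^{-2}\left|\left(e^{\ell_\gamma/2}R_\gamma-e^{-\ell_\gamma/2}\right)v\right|^2. \]
Unfolding, we see that $m(t)$ is a combination of the functions $(\cosh t-\cosh\ell_\gamma)_+^\rho$ with positive coefficients. For $t\leq1$, we have $(\cosh t-\cosh\ell)_+\leq t^2(\cosh1-\cosh\ell)_+$, hence $m(t)\leq t^{n-1}m(1)$. Counting translates of a Dirichlet domain gives $m(1)\leq\omega_n\sinh^n(D+1)$.

If $M$ contains no embedded ball of radius $n^{-\eta}$, then $\vol(M)\leq m(2n^{-\eta})$. For large $n$, this contradicts Thm.\,\ref{thm:vol} applied with $\eta/2$.
\end{proof}

\begin{remark*}
The bound on the diameter enters the proof of Thm.\,\ref{thm:vol} only through Prop.\,\ref{prop:count}, and we do not know how to remove it. The proof uses the absence of elliptic terms in \eqref{eq:tf}, so it does not address the orbifold case of the question in \cite{GLLM}.
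\end{remark*}

\end{document}
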